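\documentclass[11pt]{amsart}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\tow}{tow}

\title{The modulus of continuity for the entropy of surface diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

How precisely must a map $f$ be known in order to determine its topological entropy $h(f)$ up to a given error? In dimension one, the effect of a perturbation of size $\delta$ has been measured in several settings:
\begin{enumerate}
\item in the real quadratic family, it is at most a power of $\delta$ \cite{Gu}, \cite{DM};
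\item in terms of the kneading angle, Tiozzo \cite{Ti} showed that the local H\"older exponent off the plateaus is $h/\log 2$, and that at the Feigenbaum angle the modulus of continuity is of order $1/\log(1/\delta)$;
\item for the doubling map with a hole, the corresponding order is $\log\log(1/\delta)/\log(1/\delta)$ \cite{CT}.
\end{enumerate}

\medskip

This paper takes up the question for diffeomorphisms of a closed surface $M$. Their entropy is continuous in the $C^\infty$ topology by the work of Katok \cite{Ka}, Yomdin \cite{Y1} and Newhouse \cite{Ne}, but the proofs give no rate. To ask for a rate one has to quantify the smoothness. We denote by $\mathcal{G}(s,A)$ the set of diffeomorphisms with $\|D^k f^{\pm1}\| \le A^k k!^s$ for all $k \ge 1$ (see Section \ref{S:back}). These maps are real analytic if $s=1$, and \emph{Gevrey} if $s>1$.

The answer involves the tower function, defined by $\tow(0) := 1$ and $\tow(k+1) := 2^{\tow(k)}$, and its inverse $\log^* x := \min\{k : \tow(k) \ge x\}$.

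\begin{theorem}\label{T:main}
Let $M$ be a closed surface.
\begin{itemize}
\item[(i)] For all $s \ge 1$ and $A$ there exists $C$ such that, if $f \in \mathcal{G}(s,A)$ and $g : M \to M$ is a continuous map at $C^0$ distance at most $\delta<1$ from $f$, then
$$h(g) \ge h(f) - \frac{C}{(\log^* (1/\delta))^{1/4}}.$$
In particular, $C(\log^*(1/\delta))^{-1/4}$ is a modulus of continuity for the entropy on $\mathcal{G}(s,A)$.
\item[(ii)] For every $s>1$ there exist $C$ and a family $(\Phi_t)_{t \in [0,1]}$ of diffeomorphisms of $M$, Gevrey of order $s$ jointly in $(t,x)$, such that $h(\Phi_0)=0$ and
$$h(\Phi_t) \ge C^{-\log^*(1/t)} \qquad \textup{for all sufficiently small } t>0.$$
\end{itemize}
\end{theorem}

\noindent Thus, in every Gevrey class with $s>1$, the number of digits needed to determine the entropy up to $\epsilon$ is a tower of exponentials, of height between $c\log(1/\epsilon)$ and $C\epsilon^{-4}$. No function $1/\log\log\cdots\log(1/\delta)$ with a fixed number of logarithms is a modulus of continuity, even along a one-parameter family. This bears on Milnor's question \cite{Mi} of whether entropy can be computed in a reasonable time: for the family $\Phi_t$, one cannot even read enough digits of $t$. We do not determine the exact height of the tower, and we do not know whether (ii) holds for $s=1$.

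The closest earlier results are due to Yomdin \cite{Y2}, for analytic surface maps, and to Burguet--Liao--Yang \cite{BLY}, for ultradifferentiable maps. They bound the entropy hidden below a given scale, and deduce moduli of upper semicontinuity. Those moduli depend on the time which orbit counts take to approach their limiting growth rate, and this time is left unestimated. To our knowledge, no explicit uniform modulus was available even for the standard family or the H\'enon family.

To prove (i), we find by pigeonholing a time $L$ such that the growth rate of orbits hardly changes between $L$ and $2^{L^3}$. Most orbits of the latter length are then hyperbolic, and long enough to be closed up into horseshoes. We use Yomdin's reparametrizations \cite{Y1}, a closing argument in the style of \cite{Ka}, and a finite-time form of an idea of Buzzi--Crovisier--Sarig \cite{BCS} (see also \cite{Bu}): a curve produces no entropy while it is not being expanded.

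To prove (ii), we start from a map of zero entropy which imitates a horseshoe for $m$ steps and then undoes what it did. A perturbation of size about $2^{-m}$ makes the imitation last about $2^m$ times longer, at a rate which is smaller only by a constant factor, and this can be repeated. We borrow the undoing of a computation from Bennett \cite{Be}, self-simulation from G\'acs \cite{Ga} and Durand--Romashchenko--Shen \cite{DRS}, and the use of commutators and rescaling from the study of distortion in diffeomorphism groups \cite{CF} (compare also \cite{BGH}). The outcome is reminiscent of Gowers' lower bound for Szemer\'edi's regularity lemma \cite{Go}.

\subsection*{Relation to the H\'enon family}

For $b \neq 0$, let $h(a,b)$ be the entropy of the map $(x,y) \mapsto (a-x^2-by,\,x)$ on the set of its bounded orbits in $\R^2$ (zero if there are none).

\begin{corollary}\label{C:henon}
For every compact subset of $\{b \ne 0\}$ there exists $C$ such that any two of its points at distance at most $\delta<1$ satisfy
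$$|h(a,b)-h(a',b')| \le C (\log^*(1/\delta))^{-1/4}.$$
\end{corollary}

\section{Background material}\label{S:back}

\subsection*{Gevrey maps}
A smooth map $g$ between open subsets of Euclidean spaces is \emph{$(s,A)$-bounded} if $\|D^k g\| \le A^k k!^s$ for all $k \ge 1$. It is \emph{Gevrey of order $s$} if this holds locally for some $A$. We always take $A \ge 3$. Gevrey maps of order $s \ge 1$ are stable under products, composition, inversion and taking flows, also with parameters (see \cite{RS}). For $s>1$ there are Gevrey cutoff functions.

We fix an analytic embedding $M \subset \R^d$, with the induced Riemannian metric and the nearest point projection $\Pi$. Then $\mathcal{G}(s,A)$ is the set of diffeomorphisms $f$ such that $f \circ \Pi$ and $f^{-1} \circ \Pi$ are $(s,A)$-bounded at the points of $M$. We shall use two estimates.
\begin{itemize}
\item[(G1)] A composition of $n$ maps which are $(s,A)$-bounded is $(s,2A^n)$-bounded.
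\item[(G2)] Let $|u|_s := \sup_{k \ge 0} \|D^k u\|_\infty/k!^s$. If $u$ is $(s',A)$-bounded on a whole Euclidean space, $s'<s$ and $\|u\|_\infty \le 1$, then $|u|_s \le \|u\|_\infty^{1/2}\exp(A^C)$, where $C=C(s,s')$.
\end{itemize}
Indeed, by Fa\`a di Bruno's formula the bounds $\|D^kg_i\| \le A_iL_i^{k-1}k!^s$ imply $\|D^k(g_1 \circ g_2)\| \le A_1A_2(L_2+L_1A_2)^{k-1}k!^s$, which gives (G1) by induction. For (G2), the Landau--Kolmogorov inequality $\|v^{(k)}\| \le 2\|v\|^{1/2}\|v^{(2k)}\|^{1/2}$, applied along lines, gives $\|D^ku\| \le 2\|u\|_\infty^{1/2}(CA)^k k!^{s'}$. One then maximizes $(CA)^k/k!^{s-s'}$ over $k$.

\subsection*{Entropy}
Let $d_n(x,y) := \max_{0 \le j \le n} d(f^jx,f^jy)$, and let $N(n,\rho)$ be the least number of sets of $d_n$-diameter at most $\rho$ which cover $M$. This number is the same for $f$ and $f^{-1}$, it is submultiplicative in $n$, and
$$h(f) = \lim_{\rho \to 0}\lim_{n \to \infty}\frac1n \log N(n,\rho).$$
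For $f \in \mathcal{G}(s,A)$ we have $N(n,\rho) \le C\rho^{-2}A^{2n}$. By the variational principle, a map whose recurrent points are all periodic has zero entropy.

\section{Growth of curves}\label{S:curves}

In this section and the next, $f \in \mathcal{G}(s,A)$, we write $\Lambda := \log A$, and the constants $c, C$ depend only on $M$, $s$, $A$. Consider the measures
$$\mu_n(X) := \int_X \|Df^n(x)\|\,dx.$$
In dimension two $\|T\|/|\det T| = \|T^{-1}\|$, so $f^n$ carries $\mu_n$ to the corresponding measure for $f^{-1}$. We begin with a finite-time version of Przytycki's inequality \cite{Pr}.

\begin{lemma}\label{L:euler}
For all small $\rho$ and all $n$, one has $N(n,\rho) \le C(n+1)^2\rho^{-6}\max_{0 \le j \le n}\mu_j(M)$.
\end{lemma}

\begin{proof}
Cover $M$ by at most $C\rho^{-2}$ balls $B(x_i,\rho/4)$. Choose radii $t_{ij}$ independently and uniformly in $[\rho/4,\rho/2]$, and consider the simple closed curves $f^{-j}\partial B(x_i,t_{ij})$ for $0 \le j \le n$. If $j \le j'$, the map $x \mapsto (d(x,x_i),\, d(f^{j'-j}x,x_{i'}))$ has Jacobian at most $\|Df^{j'-j}\|$. By the area formula, the curves with distinct indices $(i,j)$ and $(i',j')$ therefore meet on average in at most $16\rho^{-2}\mu_{j'-j}(M)$ points. Fix radii for which the total number of intersections is at most its average.

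Adding a curve which meets the previous ones in $k$ points creates at most $\max(k,1)$ new complementary components. So the number of components satisfies the stated bound. If $\Omega$ is a component, then $f^j\Omega$ meets some $B(x_i,\rho/4)$, and hence lies in $B(x_i,\rho/2)$. Thus the closures of the components have $d_n$-diameter at most $\rho$.
\end{proof}

Now let $\eta>0$ be small, and fix
$$r := \lceil 2\Lambda/\eta \rceil, \qquad \ell := r^2, \qquad \rho := (2A^\ell)^{-r}\,r!^{-s-1}, \qquad h_n := \frac1n \log N(n,\rho).$$
A curve $\sigma:[0,1] \to M \subset \R^d$ is \emph{small} if $\|\sigma^{(k)}\|_\infty \le \rho$ for $1 \le k \le r$. An interval $J \subset [0,1]$ is \emph{$n$-small} for $\sigma$ if $f^n \circ \sigma|_J$, reparametrized affinely by $[0,1]$, is small. By (G1) and Fa\`a di Bruno's formula, a small curve satisfies
\begin{equation}\label{E:fdb}
\|(f^j\sigma)^{(k)}\|_\infty \le A^j\rho + r!\,(2A^\ell)^r r!^s\rho^2 \le 2A^j\rho \qquad (1 \le j \le \ell,\ 1 \le k \le r).
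\end{equation}
In particular, for every $j$ one can cut $[0,1]$ into at most $(3A)^j$ intervals which are $j$-small. The next lemma is the form of Yomdin's estimate that we need.

\begin{lemma}\label{L:yomdin}
Let $\sigma$ be a small curve and $n$ a multiple of $\ell$.
\begin{itemize}
\item[(a)] If $X$ has $d_n$-diameter at most $\rho$, then $\sigma^{-1}(X)$ is covered by at most $e^{\eta n}$ intervals which are $n$-small.
\item[(b)] If $T \ge 1$, the set of $t$ such that $|(f^j\sigma)'(t)| \le T\rho$ for all $0 \le j \le n$ is covered by at most $2Te^{\eta n}$ intervals which are $n$-small.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\gamma := f^\ell\sigma$ and $y \in M$. We claim that each of the sets $\{|\gamma-y| \le \rho\}$ and $\{|\gamma'| \le \rho\}$ is covered by $e^{\eta\ell}$ intervals which are $\ell$-small. Applying the claim $n/\ell$ times gives (a). It also gives (b) after an initial cut into $\lceil T \rceil$ equal parts, because passing to a subinterval and reparametrizing only decreases derivatives.

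Cut $[0,1]$ into $\lceil (2A^\ell)^{1/r}\rceil \le 3e^{\eta\ell/2}$ equal parts and reparametrize each one. By \eqref{E:fdb}, we now have $\|\gamma^{(r)}\| \le \rho$. So the Taylor polynomial $P$ of degree $r-1$ satisfies $\|(\gamma-P)^{(k)}\| \le \rho$ for $0 \le k \le r$. Our set lies in $\{|P-y| \le 2\rho\}$ or in $\{|P'| \le 2\rho\}$. Each of these consists of at most $r$ intervals, on which $P$ varies by at most $4\rho$. After reparametrizing such an interval, Markov's inequality gives $\|\gamma^{(k)}\| \le 5(2r^2)^k\rho$ for $1 \le k \le r$, so a last cut into $10r^2$ equal parts produces small curves. The total number is at most $30r^3e^{\eta\ell/2} \le e^{\eta\ell}$, since $\eta\ell/2 \ge r$ and $r$ is large.
\end{proof}

Fix $n$. Cover $M$ by finitely many analytic coordinate squares, and choose measurably at each $x$ a coordinate vector $u(x)$ with $|Df^nu(x)| \ge c\|Df^n(x)\|$. Each coordinate line is a union of $Cr/\rho$ small curves. Hence Fubini's theorem gives, for small $\eta$,
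\begin{equation}\label{E:fubini}
\mu_n(X) \le \rho^{-2}\sup_{\sigma \textup{ small}}\int_{X_\sigma}|(f^n\sigma)'|\,dt, \qquad X_\sigma := \{t : \sigma(t) \in X,\ \sigma'(t) \in \R\, u(\sigma(t))\}.
\end{equation}

\begin{corollary}\label{C:ball}
If $X$ has $d_n$-diameter at most $\rho$, then $\mu_n(X) \le \rho^{-2}e^{\eta n}$. Moreover, $h(f) \le h_n+\eta$ for all $n \ge 1$.
\end{corollary}

\begin{proof}
Apply Lemma \ref{L:yomdin}(a) to the largest multiple of $\ell$ not exceeding $n$. Each interval contributes at most $A^\ell\rho \le 1$ to the integral in \eqref{E:fubini}, which proves the first claim. Therefore $\mu_n(M) \le \rho^{-2}e^{\eta n}N(n,\rho)$. Lemma \ref{L:euler}, applied at arbitrarily small scales, then yields $h(f) \le \eta+\lim h_n = \eta + \inf h_n$.
\end{proof}

\section{The modulus of continuity: the upper bound}

\begin{proposition}\label{P:upper}
There exists $C$ such that, for all sufficiently small $\epsilon>0$, every continuous map $g$ with $d(f,g) \le 1/\tow(\lceil C\epsilon^{-4}\rceil)$ satisfies $h(g) \ge h(f)-\epsilon$.
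\end{proposition}

Here the threshold for $\epsilon$ depends only on $M,s,A$. We apply Section \ref{S:curves} with the parameters
$$\chi := \frac{\epsilon}{4}, \qquad \tau := \frac{\chi^2}{200\Lambda^2}, \qquad \theta := \frac{\epsilon\tau}{20\Lambda}, \qquad \eta := \frac{\epsilon\theta}{20} \asymp \epsilon^4.$$
The proof will select an integer $L \ge 1/\rho$. Since $1/\rho \ge 2^{1/\eta}$, this integer exceeds any fixed power of $1/\epsilon$.

\begin{definition}
A \emph{hyperbolic segment} of length $q \ge L^2$ is an orbit $x_j=f^jx_0$, $0 \le j \le q$, with nonzero tangent vectors $u_j=Df^ju_0$ and $v_j=Df^jv_0$, such that
\begin{equation}\label{E:hyp}
\min\left(\log\frac{|u_k|}{|u_i|},\ \log\frac{|v_i|}{|v_k|}\right) \ge \frac{\chi}{2}(k-i)-\min(z_i,z_k) \qquad (0 \le i \le k \le q),
\end{equation}
where $z_j := 2\Lambda\,(\tau\min(j,q-j)+L)$.
\end{definition}

Write $\bar u := u/|u|$. The triples $(x,\bar u,\bar v)$ form a compact manifold of dimension four, which we divide into $K \le e^{9L^2}$ \emph{cells} of diameter at most $e^{-2L^2}$. A \emph{loop} is a hyperbolic segment which starts and ends in the same cell.

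\begin{proof}[Proof of Proposition \ref{P:upper}]
We may assume $h(f) \ge \epsilon$.

\emph{Choice of two times.} Let $L_0$ be a multiple of $\ell$ in $[1/\rho,2/\rho]$, and let $L_{i+1} := 2^{L_i^3}L_i$. The numbers $h_{L_i}$ lie in $[0,2\Lambda+1]$, so there is $i \le C/\eta$ with $h_{L_{i+1}} \ge h_{L_i}-\eta$. Set $L := L_i$. By Corollary \ref{C:ball}, we have $h_L \ge h(f)-\eta \ge \epsilon/2$. By Lemma \ref{L:euler}, there is $n \le L_{i+1}$ such that
\begin{equation}\label{E:mass}
\mu_n(M) \ge e^{L_{i+1}(h_L-2\eta)} \ge e^{n(h_L-2\eta)}.
\end{equation}
As $\mu_n(M) \le CA^n$, it follows that $n \ge c\epsilon L_{i+1} \ge 2^{L^3}$. On the other hand $e^{4n} \le \tow(\lceil C/\eta \rceil)$, so we may assume $d(f,g) \le e^{-4n}$.

\emph{Most orbits keep expanding.} Call a tangent vector $u$ \emph{slow} if $|Df^ju| \le e^{\chi L}|u|$ for all $0 \le j \le L$. Let $Y$ be the set of $x$ such that $u_j := Df^ju(x)$ is slow for more than $\theta n$ values of $j \in [0,n)$. For $x \in Y$ there is an offset $o \in [0,L)$ such that at least $\theta n/L-1$ of the blocks $[o+kL,\,o+(k+1)L] \subset [0,n]$ begin with a slow vector.

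Fix $o$, this set of blocks, and a small curve $\sigma$, and cover the corresponding part of $Y_\sigma$ block by block. The first $o$ steps require at most $(3A)^L$ intervals. By Lemma \ref{L:yomdin}, a block with a slow start multiplies the number of intervals by at most $2e^{(\chi+\eta)L}$, and any other block by at most $N(L,\rho)e^{\eta L}=e^{(h_L+\eta)L}$. Each final interval contributes at most $A^L$ to the integral in \eqref{E:fubini}. There are at most $L2^{n/L}$ choices of offset and blocks, and $\theta(h_L-\chi) \ge 5\eta$. Hence
$$\mu_n(Y) \le e^{CL}\,4^{n/L}\,e^{n(h_L+\eta)-\theta n(h_L-\chi)} \le e^{n(h_L-3\eta)} \le \tfrac14\mu_n(M).$$

The same argument applies to $f^{-1}$. We obtain a set $X$ with $\mu_n(X) \ge \frac12\mu_n(M)$ such that each $x \in X$ carries vectors $u_j=Df^ju_0$ and $v_j=Df^jv_0$ with at most $2\theta n$ bad steps. Here a step $[j,j+1] \subset [0,n]$ is \emph{bad} if $u_j$ is slow for $f$ or $v_{j+1}$ is slow for $f^{-1}$. By \eqref{E:mass} and Corollary \ref{C:ball},
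\begin{equation}\label{E:many}
\textup{at least } e^{n(h_L-4\eta)} \textup{ sets of $d_n$-diameter at most $\rho$ are needed to cover } X.
\end{equation}

\emph{Hyperbolic segments.} Fix $x \in X$, and let $\beta(i,k)$ be the number of bad steps in $[i,k]$. If $u_j$ is not slow, then $|u_{j+t}| \ge e^{\chi t}|u_j|$ for some $1 \le t \le L$. In any case $|u_{j+1}| \ge e^{\chi-2\Lambda}|u_j|$. Go from $i$ to $k$ by jumps of the first kind when possible, and of the second kind otherwise. The last, incomplete jump costs at most $2\Lambda L$, so
$$\log\frac{|u_k|}{|u_i|} \ge \chi(k-i)-2\Lambda\beta(i,k)-2\Lambda L.$$
The same bound holds for $\log(|v_i|/|v_k|)$.

Call $j \in [0,n]$ a \emph{cut time} if $\beta(i,k) \le \tau(k-i)$ whenever $i \le j \le k$. Any other time is the left or the right endpoint of an interval violating this inequality. Selecting such intervals greedily, we cover the left endpoints by disjoint intervals $[j,k)$ with $\beta(j,k)>\tau(k-j)$, and similarly the right endpoints. So at most $4\theta n/\tau$ times are not cut times.

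Any stretch of length at least $L^2$ between two cut times is a hyperbolic segment. Indeed, let $[i,k]$ lie in the stretch and let $j \in \{i,k\}$ be at distance $w$ from the nearer end. Extending $[i,k]$ to that end gives $\beta(i,k) \le \tau(k-i+w)$, and \eqref{E:hyp} follows since $2\Lambda\tau \le \chi/2$.

\emph{Counting.} Let $t_1$ be the first cut time, and $t_1'$ the last cut time at which the orbit is in the same cell as at time $t_1$. Let $t_2$ be the first cut time after $t_1'$, and so on. This produces at most $K$ intervals $[t_k,t_k']$, and those of length at least $L^2$ are loops. The rest of $[0,n]$ consists of at most $K+1$ intervals, of total length at most
$$4\theta n/\tau+(K+1)(L^2+1) \le 5\theta n/\tau.$$
There are at most $(n+2)^{2K}K^K$ choices for the positions and cells of the loops. Use Lemma \ref{L:loops} below on the loops, and the bound $N(q,\rho) \le C\rho^{-2}A^{2q}$ on the rest. This covers $X$ by at most
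$$(n+2)^{2K}K^K(C\rho^{-2})^{K+1}\,A^{10\theta n/\tau}\,e^{nh(g)} \le e^{n(\eta+\epsilon/2+h(g))}$$
sets of $d_n$-diameter at most $\rho$, where we used $n \ge 2^{L^3}$. Comparing with \eqref{E:many} gives $h(g) \ge h(f)-6\eta-\epsilon/2 \ge h(f)-\epsilon$.
\end{proof}

\begin{lemma}\label{L:loops}
If $d(f,g) \le e^{-4q}$, then the initial points of the loops of length $q$ at a given cell are covered by at most $e^{qh(g)}$ sets of $d_q$-diameter at most $\rho$.
\end{lemma}

\begin{proof}
Consider a hyperbolic segment, and let $\alpha_j$ be the angle between $u_j$ and $v_j$. The integer $T := \lceil 3z_j/\chi\rceil$ is at most $4z_j/\chi \le q/2$, so one of the times $j \pm T$ lies in $[0,q]$. By \eqref{E:hyp}, the images of $\bar u_j$ and $\bar v_j$ at that time have lengths in ratio at least $e^{\chi T-2z_j} \ge 2$. Hence $|\bar u_j \pm \bar v_j| \ge A^{-2T}$, and
$$\sin\alpha_j \ge e^{-9\Lambda z_j/\chi}.$$
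Again by \eqref{E:hyp}, the numbers
$$U_j := \max_{0 \le i \le j}\left(\frac\chi2(j-i)-\log\frac{|u_j|}{|u_i|}\right), \qquad U'_j := \max_{j \le k \le q}\left(\frac\chi2(k-j)-\log\frac{|v_j|}{|v_k|}\right)$$
lie in $[0,z_j]$. Let $S_j := L^2+10\Lambda z_j/\chi$, and define
$$a_j := e^{-S_j-U_j+3\Lambda Lj/q}, \qquad b_j := e^{-S_j-U_j'-3\Lambda Lj/q}, \qquad \Psi_j(\xi,\zeta) := \exp_{x_j}(\xi a_j\bar u_j+\zeta b_j\bar v_j).$$
The boxes $\Psi_j([-1,1]^2)$ have diameter at most $Ce^{-S_j+3\Lambda L} \le \rho/10$. The chart $\Psi_j^{-1}$ magnifies distances by at most
\begin{equation}\label{E:mag}
\frac{C}{\min(a_j,b_j)\sin\alpha_j} \le Ce^{2S_j-L^2+3\Lambda L} \le e^{3q}.
\end{equation}

Say that a continuous map on $[-1,1]^2$ \emph{stretches} if it is within $\chi/10$ of a map $\mathrm{diag}(\lambda_1,\lambda_2)$ with $\lambda_1 \ge e^{\chi/4}$ and $0<\lambda_2 \le e^{-\chi/4}$. Call \emph{crossing} a path in the square which joins its vertical sides. Under a map which stretches, the image of a crossing contains a crossing.

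The map $\Psi_{j+1}^{-1}g\Psi_j$ stretches. Indeed, the derivative of $\Psi_{j+1}^{-1}f\Psi_j$ at $0$ is diagonal, and its entries satisfy the required bounds because
$$U_{j+1}-U_j \ge \frac\chi2-\log\frac{|u_{j+1}|}{|u_j|}, \qquad U_j'-U'_{j+1} \ge \frac\chi2+\log\frac{|v_{j+1}|}{|v_j|},$$
while $|S_{j+1}-S_j|$ and $3\Lambda L/q$ are at most $\chi/10$. By \eqref{E:mag}, the Taylor remainder is at most $Ce^{-L^2+9\Lambda L}$, and replacing $f$ by $g$ adds at most $e^{-q}$.

If $\widetilde\Psi_0$ is the first chart of a hyperbolic segment which starts in the cell where ours ends, then $\widetilde\Psi_0^{-1}\Psi_q$ stretches too. Indeed, by \eqref{E:mag} it differs from $\mathrm{diag}(a_q/\widetilde a_0,\,b_q/\widetilde b_0)$ by at most $Ce^{-2L^2}e^{L^2+CL/\chi}$, and we have $a_q/\widetilde a_0 \ge e^{\Lambda L}$ and $b_q/\widetilde b_0 \le e^{-\Lambda L}$.

So every finite concatenation of loops at the given cell is followed within $\rho/10$ by an orbit of $g$. Take a maximal family of such loops of length $q$ whose initial points are at $d_q$-distance more than $\rho/2$ from each other, and let $k$ be its cardinality. Concatenations of $i$ of them give $k^i$ orbits of $g$ of length $iq$ which are $\rho/4$-separated. Hence $k \le e^{qh(g)}$, and the closed $d_q$-balls of radius $\rho/2$ about these initial points form the required cover.
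\end{proof}

\section{Balanced words}

We turn to the construction, whose notation is independent of the last two sections. Fix $1<s'<s$. All functions are Gevrey of order $s'$ unless stated otherwise, products of maps are compositions, and
$$Q := [-1,1]^2, \qquad P := [-10,10]^2.$$
A \emph{column} is a map $V_\phi(x,y) := (x,\,y+\phi(x))$ with $\phi$ compactly supported. A \emph{row} is either a map $H_\psi(x,y) := (x+\psi(y),\,y)$ or the time-one map $Y_\xi$ of a vector field $\xi(y)\partial_y$, where $\psi$ and $\xi$ are compactly supported and \emph{odd}.

\begin{definition}
A word in rows and columns is \emph{balanced} if its rows alone compose to the identity, and so do its columns alone. It has \emph{radius at most $R$} if all its functions are supported in $[-R/2,R/2]$ and the maximal displacements of its letters add up to at most $R/4$. The maps given by balanced words form a group $\A$.
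\end{definition}

A balanced word of radius at most $R$ gives the identity outside $[-3R/4,3R/4]^2$, since a point outside this square is moved only by the rows or only by the columns.

\begin{lemma}\label{L:local}
Any composition of rows, columns and orientation-preserving affine maps agrees on any given compact set $X$ with an element of $\A$. Hence $\A$ is invariant under conjugation by orientation-preserving affine maps.
\end{lemma}

\begin{proof}
If $T$ moves $X$ off the support of $g$, then $gT^{-1}g^{-1}T=g$ on $X$. When $g$ is a row, take for $T$ a column. When $g$ is a column, take $T=H_\psi V_\phi$, where $V_\phi$ lifts $X$ into the upper half-plane and $H_\psi$ translates it far to the right. In both cases the word is balanced, as columns commute. Finally, the maps $(x,y+\alpha x+\alpha')$, $(x+\alpha y,y)$ and $(x,e^\alpha y)$ agree with rows or columns on compact sets, and they generate the orientation-preserving affine group.
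\end{proof}

We have no control on these elements away from $X$. The next lemma removes the unwanted dynamics.

\begin{lemma}\label{L:clean}
For every $b>2$ there exist $\kappa \in \A$ and $n_0$ with the following property. Let $g$ be a diffeomorphism supported in $[-b,b]^2$, which agrees on $[-2,2]^2$ either with $-\id$ or with a diffeomorphism supported in $Q$. Then for $n \ge n_0$ the map $\kappa^ng$ equals $g$ on $Q$, and its recurrent points outside $Q$ are fixed.
\end{lemma}

\begin{proof}
Take an odd $\xi$ such that $\xi'<0$ on $(2,2+b)$, $\xi=-1$ on $[2+b,5+b]$, $\xi'>0$ on $(5+b,5+2b)$, and $\xi=0$ on the rest of $[0,\infty)$. Let $\zeta_t$ be its flow on $\R$. Let $0 \le \phi \le 1$ be equal to $1$ on a long interval about $0$. The map $\kappa_1 := V_\phi Y_\xi V_\phi^{-1}Y_\xi^{-1} \in \A$ moves $(x,y)$ vertically by
$$\int_{z-\phi(x)}^{z}\left(1-\exp\int_0^1\xi'(\zeta_tw)\,dt\right)dw, \qquad z := \zeta_{-1}(y).$$
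The interval swept by $[z-1,z]$ in unit time has length at most $2$, so it meets at most one of the four components of $\{\xi' \ne 0\}$. Thus there are four disjoint open intervals of $y$ outside which $\kappa_1$ is the identity. On each of them $\kappa_1$ moves points weakly in one direction, independent of $x$, and strictly if $\phi(x)=1$. Two of them are adjacent to $[3+b,4+b]$ and have length at least $b$, and there the motion is towards $[3+b,4+b]$.

Conjugate $\kappa_1$ by a vertical translation and a homothety so that this interval becomes $[-1,1]$. Let $\kappa_2$ be the conjugate of the result by a quarter turn, and let $\kappa := \kappa_2\kappa_1$. Both coordinates are monotone along every orbit of $\kappa$, so its recurrent points are fixed. Moreover, $\kappa$ is the identity on $Q$, it strictly decreases $\max(|x|,|y|)$ on $[-b,b]^2 \setminus Q$, and $\kappa^n([-b,b]^2) \subset [-2,2]^2$ for large $n$.

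An orbit of $\kappa^ng$ which avoids $[-b,b]^2$ is an orbit of $\kappa^n$. Any other orbit enters $[-2,2]^2$ and stays there, and from then on $\max(|x|,|y|)$ strictly decreases as long as the orbit is outside the invariant square $Q$.
\end{proof}

\begin{corollary}\label{C:swap}
There exists $S \in \A$, supported in the interior of $Q$, which equals $-\id$ on a square $[-a,a]^2$ and whose recurrent points outside this square are fixed.
\end{corollary}

\begin{proof}
Apply Lemma \ref{L:clean} to an element of $\A$ equal to $-\id$ on $[-2,2]^2$, and rescale.
\end{proof}

Next we need horseshoes, which we use to read off digits of the coordinate $x$.

\begin{definition}
A diffeomorphism $F$ of $\R^2$ with $F(P) \subset P$ is a \emph{reader} if there are $\mu \in (0,1]$ and disjoint closed intervals $J_1,\dots,J_D \subset (-1,1)$ of equal length, called \emph{branches}, with the following properties. The points of $P$ which are mapped into the strip $|x| \le 1$ are exactly those with $x \in \bigcup J_i$, and
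$$F(x,y)=(\ell_i(x),\ \varsigma_i\mu y+k_i(x)) \qquad \textup{on } J_i \times [-10,10],$$
where $\ell_i : J_i \to [-1,1]$ is an affine bijection, $\varsigma_i=\pm1$ is the sign of its slope, and $k_i$ is affine.
\end{definition}

A composition of readers is a reader, and the numbers of branches multiply. A compactly supported reader has entropy at least $\log D$, since all itineraries through its branches occur. For $\phi$ supported in $[-1,1]$, let $\phi^F$ be equal to $\varsigma_i\,\phi\circ\ell_i$ on $J_i$ and to $0$ elsewhere. Then $(\phi^{F_1})^{F_2}=\phi^{F_1F_2}$, and if $|\phi| \le 1$ the definition gives
\begin{equation}\label{E:read}
F^{-1}V_{\mu\phi}F=V_{\phi^F} \qquad \textup{on } [-9,9]^2.
\end{equation}
So readers produce highly oscillating columns. Conversely, such columns produce readers, as we now show.

A \emph{pattern} $\I$ is a nonempty finite family of disjoint closed subintervals of $[-1,1]$, of a common length $2/E$. For $\alpha$ supported in $(-1,1)$, let $\alpha_\I(x) := \alpha(E(x-x_I))$ on each interval $I \in \I$ of center $x_I$, and $\alpha_\I := 0$ elsewhere. Note that if $\alpha$ is odd and $\I$ is the family of branches of $F$, then $\alpha_\I=\alpha^F$.

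Fix odd functions $\beta,\beta_1$ supported in $(-1,1)$ as follows. We require that $|\beta| \le 6$, and that $\{|3+\beta| \le 2\}$ consists of two intervals in $(0,1)$. On the left one $\beta$ has slope $-100$ and $\beta_1=2$. On the right one $\beta$ has slope $100$ and $\beta_1=1$. The columns $V_{\alpha_\I}$ with $\alpha \in \{\pm\beta_1,\pm(\beta-\beta_1)\}$ are called \emph{wild}.

\begin{lemma}\label{L:reader}
For every pattern $\I$ there is a reader $F_\I \in \A$ with $2|\I|$ branches, on which $\ell_i=3+\beta_\I$. It is given by a balanced word of bounded radius, in which the only letters depending on $\I$ are four wild columns and two rows $H_{\pm\psi/(100E)}$, with $\psi$ fixed. If all the other columns are deleted, the word gives the identity.
\end{lemma}

\begin{proof}
Let $\epsilon_0$ be small. Take $\psi$ odd and compactly supported, with $|\psi| \le 20\epsilon_0$, and with $\psi(1+t)=-t$ and $\psi(2+t)=t$ for $|t| \le 10\epsilon_0$. Apply in succession the five maps
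$$(x,y) \mapsto (x,\epsilon_0y), \qquad V_{(\beta_1)_\I}, \qquad H_{\psi/(100E)}, \qquad V_{(\beta-\beta_1)_\I}, \qquad (x,y) \mapsto (y+3,-x/2).$$
A point $(x,y) \in P$ goes to $(X,-x'/2)$, where
$$x'=x+\frac{\psi(\epsilon_0y+(\beta_1)_\I(x))}{100E}, \qquad X=3+\epsilon_0y+(\beta_1)_\I(x)+(\beta-\beta_1)_\I(x').$$
If $\epsilon_0$ is small enough, independently of $\I$, then $|X-3-\beta_\I(x)| \le 1/2$. So $P$ is mapped into itself, and $|X| \le 1$ is possible only where $|3+\beta_\I(x)| \le 3/2$. At such a point, $x$ and $x'$ lie in an interval where $\beta_\I$ has slope $100\varsigma E$, with $\varsigma=\pm1$, and $(\beta_1)_\I$ is constant. There $x'=x-\varsigma\epsilon_0y/(100E)$ and $X=3+\beta_\I(x)$. Hence the composition is a reader, with $\mu=\epsilon_0/(200E)$.

The successive images of $P$ stay in a square independent of $\I$. On this square, replace each wild column $g$ by $gT^{-1}g^{-1}T$, where $T$ is a fixed \emph{balanced} word acting on the square as a large horizontal translation. Replace the other three maps by the words of Lemma \ref{L:local}. Deleting the columns of $T$ turns $gT^{-1}g^{-1}T$ into the identity, which proves the last claim.
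\end{proof}

\section{The lower bound}

We fix the following objects, in this order.
\begin{enumerate}
\item The map $S$ of Corollary \ref{C:swap}.
\item The reader $B := F_{\{I\}}$, where the short interval $I$ is placed so that the two branches are symmetric, say $\pm[x_0-\lambda,x_0+\lambda]$ with $x_0>0$. Let $e_0(x,y) := (x_0+\lambda x,\lambda y)$ and $e_1 := -e_0$. Then $\lambda<1/2$, and the first coordinates of $e_0,e_1$ are the inverses of the maps $\ell_i$ of $B$. We take $I$ so short that $e_0(Q) \subset [-a,a]^2$.
\item An element $Z \in \A$ equal to $e_1$ on $Q$. An element $W \in \A$ equal on $P$ to a row $Y_{\xi_0}$, where $\xi_0$ is supported in $(-2,2)$ and $\xi_0(y)=y\log(1/\lambda)$ on $[-1,1]$.
\item For every odd $\xi$ supported in $[-1,1]$, the word $\Upsilon_\xi := Y_\xi T^{-1}Y_\xi^{-1}T$, where $T$ is a fixed column chosen so that $\Upsilon_\xi=Y_\xi$ on $P$. These words have bounded radius.
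\item A number $b \ge 12$ which bounds the radii of the words for $Z$, $SZ$, $W$, all $F_\I$ and all $\Upsilon_\xi$. The map $\kappa$ of Lemma \ref{L:clean} for this $b$, and a number $R>b$ which also bounds the radius of a word for $\kappa$. For any function $\phi$ we write $\phi_R(x) := \phi(Rx)/R$.
\item The reader $N := F_{\{[-1/R,1/R]\}}$. The finite set $\Xi$ of all $\pm\xi$ such that $Y_\xi$ occurs in the words for $Z$, $SZ$, $W$, $\kappa$ or $F_\I$.
\end{enumerate}

For an integer $0 \le i<2^m$ with binary expansion $i=\sum_{j=1}^m w_j2^{j-1}$, let $e_{m,i} := e_{w_1}\cdots e_{w_m}$. The $2^m$ disjoint squares $e_{m,i}(Q)$ lie over the branches of $B^m$. They are permuted by the familiar period doubling construction \cite{BF}, which has a short expression in terms of $m$-th powers.

\begin{lemma}\label{L:odometer}
The map $\omega_m := (SZ)^mZ^{-m}$ is supported in $Q$, its recurrent points are periodic, and $\omega_me_{m,i}=e_{m,i+1}$ on $Q$, with indices mod $2^m$.
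\end{lemma}

\begin{proof}
We have $\omega_0=\id$ and, by induction, $\omega_m=SZ\omega_{m-1}Z^{-1}=Se_1\omega_{m-1}e_1^{-1}$. Hence $\omega_me_0=e_1$ and $\omega_me_1=e_0\omega_{m-1}$ on $Q$, which is the rule for adding $1$ with carry. Outside the invariant set $e_0(Q) \cup e_1(Q)$ we have $\omega_m=S$, and on each of these two squares $\omega_m^2$ is conjugate to $\omega_{m-1}|_Q$.
\end{proof}

Given an integer $m$ and a pattern $\I$, consider the maps
\begin{equation}\label{E:list}
\id,\quad Z,\quad SZ,\quad W,\quad B,\quad N,\quad \kappa,\quad F_\I,\quad \Upsilon_{\xi_R/m}\ \ (\xi \in \Xi),
\end{equation}
and their inverses. We label them by a finite set of \emph{names}, the same for all $(m,\I)$. A \emph{program} of length $p$ is a sequence of names $\mathbf{a}=(a_0,\dots,a_{p-1})$. Given also diffeomorphisms $\mathbf{K}=(K_0,\dots,K_{p-1})$ supported in $(-b,b)^2$, which we call \emph{kicks}, we set
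$$G_{m,\I}(\mathbf{a},\mathbf{K}) := K_{p-1}\,a_{p-1}^m\cdots K_1\,a_1^m\,K_0\,a_0^m,$$
where each name stands for the corresponding map. The main step is that one program, with exponentially small kicks, can simulate every program of the same length with an exponentially larger $m$.

\begin{proposition}\label{P:simulate}
There exist a program $\mathbf{a}$ of length $p=2^c$, an index $*$, diffeomorphisms $\pi_0,\dots,\pi_{p-1}$ of $\R^2$ which are affine outside a compact set, and a finite set $\mathcal{X}$ of vector fields supported in $(-b,b)^2$, with the following property.

Let $m$ be sufficiently large, let $\I$ be any pattern, and let $m' := 2^m/p$. Then there is a pattern $\I'$ with $|\I'| \ge (2|\I|)^m$ such that, for every program $\mathbf{a}'$ of length $p$, one can choose kicks $K_i$ for $i \ne *$ so that:
\begin{itemize}
\item[(a)] each of them is the time-$t$ map of a field in $\mathcal{X}$, with $|t| \le p2^{-m}$;
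\item[(b)] for any kicks $\mathbf{K}'$, the maps $\pi_uK'_u\pi_u^{-1}$ have disjoint supports in $(-b,b)^2$. If $K_*$ is their product, then $G_{m,\I}(\mathbf{a},\mathbf{K})$ cyclically permutes $2^m$ disjoint squares, with first return map conjugate to $G_{m',\I'}(\mathbf{a}',\mathbf{K}')$ on $[-R,R]^2$, and its recurrent points outside these squares are periodic.
\end{itemize}
\end{proposition}

\begin{proof}
The branches of the reader $F_\I^mN^m$ lie in $[-1/R,1/R]$. Let $\I'$ consist of their images under multiplication by $R$. On the $i$-th square we use the chart $\hat e_i(z) := e_{m,i}(z/R)$, and we call $\lfloor i/m'\rfloor \in \{0,\dots,p-1\}$ its \emph{zone}. The value of $p$ will be fixed at the end. The main part of the program will produce, on $[-2,2]^2$, the map
$$\Delta := \prod_{i=0}^{2^m-1}\hat e_i\,a'_{\lfloor i/m'\rfloor}\,\hat e_i^{-1},$$
where the names in $\mathbf{a}'$ refer to $(m',\I')$. The $i$-th factor is supported in the $i$-th square.

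\emph{Acting on many squares at once.} Fix a name, and let $g_1\cdots g_l$ be its balanced word for $(m',\I')$. Call a zone $u$, and its squares, \emph{selected} if $a'_u$ is this name. Only columns which depend on $\I'$ count as wild here, so those in $B$ and $N$ do not. To each letter $g$ we associate a map $\hat g$:
\begin{itemize}
\item if $g$ is a row, then $\hat g := \hat e_ig\hat e_i^{-1}$. This does not depend on $i$, because the squares are centered on the $x$-axis and rows commute with $-\id$ and with horizontal translations;
\item if $g$ is a wild column, then $\hat g$ is the product of the maps $\hat e_ig\hat e_i^{-1}$ over all squares;
\item if $g$ is any other column, then $\hat g$ is the same product over the selected squares.
\end{itemize}
We claim that $\hat g_1\cdots\hat g_l$ acts as $g_1\cdots g_l$ in the chart of each selected square, and as the identity elsewhere. Suppose that a point has first coordinate in $[-3R/4,3R/4]$ in some chart $\hat e_i$. This coordinate then stays in $[-R,R]$, so the columns of the other squares do not act on the point. It is moved by the full word if the square is selected. Otherwise it is moved only by the rows and the wild columns, and these compose to the identity, by balance or by Lemma \ref{L:reader}. Any other point is moved only by the rows. This proves the claim, and the product over all names is $\Delta$.

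\emph{Producing the letters.} We now write each $\hat g$, on $[-9,9]^2$, as a product of at most six $m$-th powers of maps \eqref{E:list} other than $\kappa$, or of their inverses, and at most one kick as in (a). Let $\vartheta$ be a cutoff function equal to $1$ on $P$ and supported in $[-11,11]^2$, and write $\exp$ for the time-one map of a vector field. There are five kinds of letters.

(1) Let $g=V_\phi$ be a column which is not wild, so that $\phi$ belongs to a fixed finite set. Over the selected squares, $\hat g$ is the column of the function $(\lambda^m\phi_R)^{B^m}$. The zone of $i$ is given by the last $c$ digits $w_j$. So $B^m$ maps the part of $P$ over a square of zone $u$ into $P_u := B^c(J_u \times [-10,10])$, where $J_u$ is the branch of $B^c$ under $e_{c,u}(Q)$. The compact sets $P_u$ are disjoint. Choose a function $\vartheta'$ equal to $1$ near the selected ones and to $0$ near the others, depending only on the set of selected zones. By \eqref{E:read},
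$$\hat g=B^{-m}\exp(\mu\lambda^m\,\vartheta\vartheta'\phi_R(x)\partial_y)\,B^m,$$
where $\mu$ is the constant of the reader $B^m$.

(2) Let $g=V_{\alpha_{\I'}}$ be wild. Since $\alpha$ is odd, $(\alpha_{\I'})_R=R^{-1}\alpha^{F_\I^mN^m}$. Let $F := F_\I^mN^mB^m$, and let $\mu$ be its constant. By \eqref{E:read},
$$\hat g=F^{-1}\exp(\mu\lambda^mR^{-1}\,\vartheta\alpha(x)\partial_y)\,F.$$

(3) Let $g=H_{t\psi}$, with $\psi$ in a fixed finite set and $|t| \le 1$. On $P$, the map $W^m$ multiplies $y$ by $\lambda^{-m}$ when $|y| \le \lambda^m$, and sends the other points into $\{|y|>1\}$. Hence
$$\hat g=W^{-m}\exp(t\lambda^m\,\vartheta\psi_R(y)\partial_x)\,W^m.$$

(4) Let $g=Y_\xi$ with $\xi \in \Xi$. In the same way $\hat g=W^{-m}Y_{\xi_R}W^m=W^{-m}(\Upsilon_{\xi_R/m})^m\,W^m$.

(5) Let $g=Y_{\xi_R/m'}$ with $\xi \in \Xi$. Since $1/m'=p2^{-m}$, we have
$$\hat g=W^{-m}\exp(p2^{-m}\,\vartheta\,(\xi_R)_R(y)\partial_y)\,W^m.$$

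The number of letters is bounded, and each $\hat g$ moves points by at most $\lambda^m$. So for large $m$ the product of all these expressions equals $\Delta$ on $[-2,2]^2$. It is supported in $[-b,b]^2$.

\emph{The end of the program.} We follow this product by $\kappa^m(SZ)^mK_*Z^{-m}$. Now observe that the sequence of $m$-th powers which we have written, and the positions of the kicks, do not depend on $p$, $m$, $\I$ or $\mathbf{a}'$. Indeed, the program $\mathbf{a}'$ enters only through the functions $\vartheta'$. So we may take for $p$ a power of $2$ larger than the total number of factors, and pad with identities to obtain a program $\mathbf{a}$ of length $p$. Once $p$ is fixed, only finitely many vector fields occur, which proves (a).

Let $\pi_u(z) := Z^{-c}e_{c,u}(z/R)$. The sets $\pi_u([-R,R]^2)$ are disjoint and lie in $Z^{-c}(Q) \subset (-b,b)^2$. On $[-R,R]^2$ we have
$$Z^m\pi_u(z)=e_1^{m-c}e_{c,u}(z/R)=\hat e_{i(u)}(z),$$
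where $i(u) := (u+1)m'-1$ is the last square of zone $u$. Hence, before $\kappa^m$ is applied, our map agrees on $[-2,2]^2$ with
$$\omega_m\circ\prod_u\hat e_{i(u)}K_u'\hat e_{i(u)}^{-1}\circ\Delta,$$
which is supported in $Q$. By Lemmas \ref{L:clean} and \ref{L:odometer}, the map $G_{m,\I}(\mathbf{a},\mathbf{K})$ permutes the squares cyclically, and its other recurrent points are periodic. In the charts $\hat e_i$, a passage through zone $u$ applies $K_u'(a_u')^{m'}$. This proves (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Part (i) follows from Proposition \ref{P:upper} when $\log^*(1/\delta)$ is large, and from $h(f) \le 2\log A$ otherwise.

For (ii), take any pattern $\I_0$ and a large $m_0$, and define $(m_{j+1},\I_{j+1}) := (m_j',\I_j')$ by Proposition \ref{P:simulate}. Then
$$pm_{j+1}=2^{m_j}, \qquad m_j \ge \tow(j+1), \qquad \log(2|\I_{j+1}|) \ge m_0m_1\cdots m_j\log2.$$
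For $k \ge 1$ we define two compactly supported diffeomorphisms $f_k,g_k$ of $\R^2$, both of the form $G_{m_0,\I_0}(\mathbf{a},\mathbf{K}^{(0)})$. Set $\mathbf{K}^{(k+1)} := (\id,\dots,\id)$. For $j=k,\dots,0$, let $\mathbf{K}^{(j)}$ be the kicks given by Proposition \ref{P:simulate} for $(m_j,\I_j)$ and $\mathbf{K}'=\mathbf{K}^{(j+1)}$. For $j<k$ we take $\mathbf{a}'=\mathbf{a}$. For $j=k$ we take all entries of $\mathbf{a}'$ equal to $\id$ in the case of $f_k$, and to $F_{\I_{k+1}}$ in the case of $g_k$.

The innermost return map of $f_k$ is the identity. So all recurrent points of $f_k$ are periodic, and $h(f_k)=0$. The innermost return map of $g_k$ is $F_{\I_{k+1}}^{pm_{k+1}}$, and the return time is $2^{m_0+\dots+m_k}=p^{k+1}m_1\cdots m_{k+1}$. Therefore
\begin{equation}\label{E:entropy}
h(g_k) \ge \frac{pm_{k+1}\cdot m_0m_1\cdots m_k\log2}{p^{k+1}m_1\cdots m_{k+1}} \ge p^{-k}.
\end{equation}

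In these maps, a kick $K_i^{(j)}$ with $i \ne *$ appears conjugated by a composition of $j$ of the maps $\pi_u$. So $f_k$ and $g_k$ are locally compositions of $O(k)$ maps which are $(s',C)$-bounded, and by (G1) they are $(s',C^k)$-bounded. Moreover, $f_k$, $g_k$ and $f_{k+1}$ differ only through such kicks with $j \ge k$, so their mutual $C^0$ distances are at most $C^k2^{-m_k}$. By (G2), for large $k$,
$$|g_k-f_k|_s+|f_{k+1}-f_k|_s \le 2^{-m_k/3}.$$
The same holds for the inverses. Hence $f_k$ and $g_k$ converge to a compactly supported diffeomorphism $f$, Gevrey of order $s$.

Let $t_k := 1/\tow(k)$. Let $0 \le \varphi \le 1$ be Gevrey of order $s'$, equal to $0$ on $(-\infty,1/2]$ and to $1$ on $[1,\infty)$. Define
$$\Theta_t := f+\sum_{k \ge k_0}\varphi(t/t_k)\,(g_k-g_{k+1}).$$
Since $1/t_k \le \log_2m_k$, estimate (G2) gives $|\varphi(\cdot/t_k)|_s \le \exp((\log m_k)^C)$. So the series is Gevrey of order $s$ in $(t,x)$, and for large $k_0$ every $\Theta_t$ is a diffeomorphism. We have $\Theta_0=f$, and $\Theta_t=g_k$ for $t_k \le t \le t_{k-1}/2$ and $k \ge k_0$.

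Finally, let $\Phi_t$ consist of a copy of $\Theta_t$ and a copy of $\Theta_{t/2}$ in two disjoint analytic coordinate squares of $M$, extended by the identity. The map $\Phi_0$ belongs to some $\mathcal{G}(s,A)$ and is a uniform limit of maps of zero entropy, so $h(\Phi_0)=0$ by part (i). If $t>0$ is small and $k=\log^*(1/t)$, then $t_k \le t<t_{k-1}$, so one of $\Theta_t$ and $\Theta_{t/2}$ equals $g_k$. By \eqref{E:entropy}, we get $h(\Phi_t) \ge p^{-\log^*(1/t)}$.
\end{proof}

\subsection{Relation to the H\'enon family}

\begin{proof}[Proof of Corollary \ref{C:henon}]
We may assume that the parameter $b$ has constant sign on the compact set. It suffices to find a Gevrey family of torus diffeomorphisms with entropy $h(a,b)$, and to apply Theorem \ref{T:main}(i).

Let $J(x,y) := (x,\mathrm{sign}(b)y)$. The H\'enon map is $J$ followed by the time-one maps of the fields $\log|b|\,y\partial_y$, $\frac\pi2(x\partial_y-y\partial_x)$ and $(a-y^2)\partial_x$. Take $T$ large, so that in particular all bounded orbits lie in $(-T/2,T/2)^2$. Cutting off the three fields, we get a Gevrey family of diffeomorphisms $\tilde f$, equal to the H\'enon map on $D := [-T-1,T+1]^2$ and to $J$ outside a larger square $D' := [-T',T']^2$.

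Let $k$ be an odd Gevrey diffeomorphism of $\R$ with $|k(x)| \le |x|$, equal to the identity on $[-T,T]$ and outside a compact set. We require that $k(T') \le T+1$, that $k' \le 1$ on $[0,T']$, and that $k' \le T^{-3}$ on $[2T,T']$. Then $\hat f := (k \times k)\circ\tilde f$ defines a diffeomorphism of a large square torus.

Along an orbit which avoids $D'$, both $|x|$ and $|y|$ are nonincreasing, so such an orbit is recurrent only if it is periodic. All other orbits enter $D$ and stay there. At a point of $D$ with $|x| \ge T/2$ we have $a-x^2-by \le -2T$, so the orbit enters the convex set $D \cap \{x \le -T\}$ and never leaves it. On this set the first row of $D\hat f$ is $O(T^{-2})$ and the second is $(k'(x),0)$, so $\hat f^2$ is a contraction. The remaining recurrent orbits stay in $(-T/2,T/2)^2$, and the full orbits of $\hat f$ in this square are exactly the bounded orbits of the H\'enon map. Hence $h(\hat f)=h(a,b)$.
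\end{proof}

\end{document}
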